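\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand\e{\varepsilon}
\newcommand\R{\mathbb R}
\newcommand\F{\mathcal F}
\newcommand\G{\mathcal G}
\DeclareMathOper{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\begin{document}
\title{\textbf{Minimality and uniqueness of the triangular Abrikosov lattice at weak magnetic fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the magnetic Ginzburg-Landau equations
\[
-D_A^2\phi=\frac\lambda2(1-|\phi|^2)\phi,\qquad -\nabla^\perp\curl A=\operatorname{Im}(\bar\phi D_A\phi),\quad\text{in}\quad\Omega,
\]
where $\Omega$ is a flat torus carrying $N$ flux quanta and $\lambda$ is a large but fixed coupling constant. We prove that, when the mean magnetic field is below a threshold depending only on $\lambda$, no configuration has less energy per flux quantum than the triangular lattice solution, and only this solution gives equality. The threshold is independent of $N$ and of the shape of $\Omega$. This proves Abrikosov's lattice conjecture for strongly type II superconductors near the first critical field. The main step is to show, uniformly in $N$, that the vortices of a minimizer cannot collapse.
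\end{abstract}

\section{Introduction}
Our subject is the Ginzburg-Landau system
\begin{equation}\label{GL}
-D_A^2\phi=\frac\lambda2(1-|\phi|^2)\phi,\qquad -\nabla^\perp h=\operatorname{Im}(\bar\phi D_A\phi),\quad\text{in}\quad\Omega=\R^2/\Gamma.
\end{equation}
Here $\Gamma$ is a lattice, $D_A=\nabla-iA$, $h=\curl A$ and $\nabla^\perp=(-\partial_2,\partial_1)$. A \emph{configuration} $u=(\phi,A)$ consists of an $H^1$ section and an $H^1$ unitary connection of a Hermitian line bundle over $\Omega$. Its degree is $\deg u=\frac1{2\pi}\int_\Omega h$. We identify $u$ with its lift to $\R^2$.

System \eqref{GL} is the Euler-Lagrange equation of
\[
E(u)=\frac12\int_\Omega |D_A\phi|^2+h^2+\frac\lambda4(1-|\phi|^2)^2,
\]
the free energy of a superconductor with order parameter $\phi$ and magnetic field $h$. The value $\lambda=1$ is self-dual, and $\lambda>1$ describes type II materials; see Jaffe-Taubes \cite{JT}. Abrikosov \cite{Ab} predicted that the vortices of a type II superconductor form a lattice. Since his work and that of Kleiner-Roth-Autler \cite{KRA}, the ground state has been expected to be the triangular lattice. We refer to Serfaty \cite{Se} for a survey of this conjecture.

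Sigal-Tzaneteas \cite{ST} constructed lattice solutions at weak fields. Near the second critical field, Tzaneteas-Sigal \cite{TS} showed that the triangular shape is optimal among lattices with one flux quantum per cell. Both works impose the periodicity in advance. Sandier-Serfaty \cite{SS} considered general minimizers as $\lambda\to\infty$. They derived a renormalized energy for the vortex positions and proved that the triangular lattice minimizes it among lattices. Such a limit determines the energy up to a small error per vortex, so even a complete solution of the limit problem does not by itself give periodicity at fixed $\lambda$. We know of no earlier result at weak fields which compares a lattice solution exactly with all configurations, for all $N$.

Our starting point is the uniqueness and non-degeneracy of a single vortex. Let $e_1$ be the infimum of $E$ over finite energy configurations of degree one on $\R^2$.

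\smallskip\noindent
{\bf Theorem A.} \cite{Ri,PR,ABG} {\it For large $\lambda$, $e_1$ is attained. Up to translation and gauge the minimizer is unique, and it is the radial vortex $u_1=(f_1(r)e^{i\theta},(1-m(r))\nabla\theta)$.}

\smallskip
For a perturbation $\eta=(\xi,a)$ of $u=(\phi,A)$ put
\[
\G_u\eta=\operatorname{Im}(\bar\phi\xi)-\dv a,\qquad Q_u(\eta)=E''(u)(\eta,\eta)+\|\G_u\eta\|_{L^2}^2 .
\]

\noindent
{\bf Theorem B.} \cite{GS} {\it The kernel of $Q_{u_1}$ is spanned by the two translation modes, whose first components are the covariant derivatives of $f_1e^{i\theta}$. On their orthogonal complement, $Q_{u_1}(\eta)\ge c\|\eta\|_{L^2}^2$ with $c>0$.}

\smallskip
Let $\Lambda_d=d(\mathbb Z+e^{i\pi/3}\mathbb Z)$, and let $S_d=\sqrt3d^2/2$ be the area of its cell. By $K_0,I_0$ we denote the modified Bessel functions.

\begin{theorem}\label{thm1}
There is $\lambda_0$ such that for every $\lambda\ge\lambda_0$ there are $d_0,\beta>0$ with the following properties. For $d\ge d_0$, \eqref{GL} has a solution $u_d$ of degree one on $\R^2/\Lambda_d$, with energy
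\[
e(d)=e_1+6\pi\beta^2K_0(d)+O(e^{-3d/2}).
\]
For every $N\ge1$, every flat torus $\Omega$ of area $NS_d$ and every configuration $u$ of degree $N$ on $\Omega$,
\[
E(u)\ge Ne(d).
\]
Equality holds if and only if the lift of $u$ is $u_d$, up to a rigid motion and a gauge transformation.
\end{theorem}

In an applied field $H$ one minimizes $E-H\int_\Omega h$ over all degrees. The following estimate for this problem is the main analytic step.

\begin{theorem}\label{thm2}
Let $\lambda\ge\lambda_0$ and $e_1<\mu\le e_1+1$, and let all nonzero vectors of $\Gamma$ have length at least $10$. If $u$ minimizes $E-\mu\deg$ on $\Omega$, then every zero of $\phi$ is non-degenerate of degree $+1$, and distinct zeros $p,q\in\R^2$ satisfy
\[
K_0(|p-q|)\le\mu-e_1 .
\]
\end{theorem}

We also obtain the transition at the first critical field $H_{c_1}=e_1/2\pi$.

\begin{corollary}\label{cor}
Let $\lambda\ge\lambda_0$, and minimize $|\Omega|^{-1}(E(u)-H\int_\Omega h)$ over all flat tori and all configurations. For $0\le H\le H_{c_1}$ the minimum is attained by the vacuum $(1,0)$. There is $H_0>H_{c_1}$ such that for each $H\in(H_{c_1},H_0)$ it is negative and is attained by some $u_d$.
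\end{corollary}

We do not treat moderate $\lambda$ or intermediate fields, and $\lambda_0,d_0$ are not explicit.

The scheme of the proof comes from Huang-Lin \cite{HL}, who studied the self-dual Chern-Simons equation with prescribed collapsing vortices. They compare the distances between vortices with the core size, identify each blow-up limit by a planar uniqueness theorem, and transfer the invertibility of the planar linearized operator to the torus. This gives both a construction and exact uniqueness.

In our problem the vortices are free and their number is unbounded, so two further steps are needed. First, we rewrite the energy so that a vortex core can be deleted or moved at a computable cost. A blow-up at the closest pair then excludes collapse. This use of the minimum principle goes back to Lieb's separation argument for point charges; see \cite{RS}. Second, we build the exact lattice solution into the approximate solution. All errors then become quadratic in the distortion of the lattice, and a Voronoi cell inequality absorbs them. This last part follows ideas of Fejes T\'oth \cite{FT} and of Theil's crystallization theorem for particles \cite{Th}.

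Section 2 contains the a priori estimates and the comparison principle for cores. Theorem \ref{thm2} is proved in Section 3. In Section 4 we construct $u_d$ and the approximate solutions. Theorem \ref{thm1} and Corollary \ref{cor} are proved in Section 5.

\section{Preliminaries}
The fundamental solution of $1-\Delta$ on $\R^2$ is $K=\frac1{2\pi}K_0(|x|)$. We use the following facts.
\begin{itemize}
\item[(a)] $K_0$ is positive, decreasing and convex. We have $K_0(r)=-\ln r+\text{const}+o(1)$ as $r\to0$, and $(-1)^kK_0^{(k)}(r)\sim\sqrt{\pi/2r}\,e^{-r}$ as $r\to\infty$.
\item[(b)] If $\Delta g=g$ near $\overline{B_r(x)}$, the mean of $g$ on $\partial B_r(x)$ is $I_0(r)g(x)$.
\item[(c)] For $\Gamma$ as in Theorem \ref{thm2}, the Green function of $1-\Delta$ on $\Omega$ differs from $K$ by a function bounded in $C^1(B_2)$, uniformly in $\Gamma$.
\end{itemize}
We write $\langle\omega,\omega'\rangle=\int\omega\,(1-\Delta)^{-1}\omega'$. This is taken on $\Omega$ unless a subscript $\R^2$ is shown. We also need the classification of Shafrir, Sandier and Mironescu.

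\smallskip\noindent
{\bf Theorem C.} \cite{Sh,Sa,Mi} {\it Let $U:\R^2\to\mathbb C$ minimize $\int|\nabla U|^2+\frac14(1-|U|^2)^2$ under compactly supported perturbations. Then, up to a translation and a constant phase, $U=1$ or $U=F(r)e^{\pm i\theta}$.}

\smallskip
Here $F$ is the standard increasing profile, with $F(0)=0$, $F'(0)>0$, $1-F=O(r^{-2})$ and $F'=O(r^{-3})$.

In Sections 2 and 3, $u$ is a minimizer as in Theorem \ref{thm2}. Minimizers exist by the direct method, since $E\ge2\pi^2(\deg u)^2/|\Omega|$. They are smooth in a suitable gauge and satisfy $|\phi|\le1$. Put
\[
\e=\lambda^{-1/2},\quad L=|\ln\e|,\quad f=|\phi|,\quad s=1-f^2,\quad j=-\nabla^\perp h=f^2v .
\]
Thus $v=\nabla\arg\phi-A$. Let $Z\subset\R^2$ be the zero set of $\phi$, and let $\varrho(x)=\dist(x,Z)$. Outside $Z$, with $w=1-f$,
\begin{equation}\label{scalar}
\dv(f^{-2}\nabla h)=h,\qquad -\Delta w+\frac\lambda2f(1+f)w=f|v|^2 .
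\end{equation}
Until Lemma \ref{conv}, constants are independent of $\lambda,\mu,\Omega$ and $u$, and $o(1)$ refers to $\e\to0$. The test configuration $(\min(r/\e,1)e^{i\theta},\min(r,1)^2\nabla\theta)$ gives $\mu\le\pi L+C$.

\begin{lemma}\label{core}
Let $\e\to0$ along a sequence of minimizers, and rescale by $\e$ around arbitrary points. In suitable gauges, a subsequence converges in $C^\infty_{loc}$ to $(U,0)$, with $U$ as in Theorem C.
\end{lemma}
\begin{proof}
For real $\zeta$, \eqref{GL} gives
\[
\int|D_A(\zeta\phi)|^2=\int|\nabla\zeta|^2f^2+\frac\lambda2\zeta^2sf^2 .
\]
Hence $\int_{B_r}|D_A\phi|^2\le C\lambda r^2$ on every disc of radius $r\in[\e,1]$.

Now take $0\le\zeta\le1$ with $\zeta=0$ on $B_1$ and $\zeta=1$ outside $B_2$. Replacing $\phi$ by $\zeta\phi$ costs at most $C\lambda$. Since $\zeta\phi=0$ on $B_1$, we may then replace $h$ there by a constant in $[0,2)$ with the same integral modulo $2\pi$, changing the bundle accordingly. Minimality gives $\int_{B_1}(h-\mu/2\pi)^2\le C\lambda$, so $\int_{B_1}h^2\le C\lambda$.

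As $|\nabla h|\le|D_A\phi|$, Poincar\'e's inequality on dyadic discs bounds the mean of $h^2$ on $B_{2\e}$ by $C\e^{-2}$. So the rescaled field $\e^2h$ tends to $0$ in $L^2_{loc}$. Elliptic estimates in Coulomb gauge give smooth convergence to some $(U,0)$. Varying $\phi$ alone shows that $U$ is locally minimizing.
\end{proof}

Consequently, for small $\e$, every $p\in Z$ is non-degenerate, of degree $n_p=\pm1$. The least distance $\ell$ between distinct points of $Z$ satisfies $\ell/\e\to\infty$. Moreover,
\[
|D_A\phi|\le C/\e,\qquad f\ge c\min(1,\varrho/\e).
\]
We fix $R_0$ so that on $\{\varrho\ge R_0\e\}$ we have $f^2\ge0.99$, and $f^{-2}$ is close enough to $1$ for the interior $W^{1,4}$ estimate to hold for $\dv(f^{-2}\nabla\,\cdot)$. If $\chi$ is supported in this set, testing \eqref{scalar} with $\chi^2w$ gives
\begin{equation}\label{west}
\int|\nabla(\chi w)|^2+\frac\lambda2\int\chi^2w^2\le\int\chi^2w|v|^2+\int w^2|\nabla\chi|^2 .
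\end{equation}
Since $\curl v=2\pi\sum n_p\delta_p-h$, we also have
\[
(1-\Delta)h=\omega:=2\pi\sum_{p\in Z}n_p\delta_p-\curl(sv).
\]

A \emph{piece} is a triple $P=(\sigma,Y,\nu)$, on $\Omega$ or compactly supported in $\R^2$, of the following kind. The measure $\nu$ is a finite sum of signed Dirac masses. Near each of its atoms, $P$ is a translate of $(s,v,n_p\delta_p)$ near some $p\in Z$. Elsewhere $\sigma$ is smooth with $0\le\sigma<1$, and $Y$ is a smooth vector field near $\operatorname{supp}\sigma$. Let $\deg P$ be the total mass of $\nu$. Put $\omega_P=2\pi\nu-\curl(\sigma Y)$, which is a smooth function, and
\[
\F(P)=\frac12\langle\omega_P,\omega_P\rangle+\frac12\int|\nabla\sqrt{1-\sigma}|^2+\frac\lambda4\sigma^2+\sigma(1-\sigma)|Y|^2 .
\]

\begin{lemma}\label{piece}
For every piece $P$ there is a configuration of degree $\deg P$ with energy at most $\F(P)$. Moreover $E(u)=\F(s,v,\sum n_p\delta_p)$.
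\end{lemma}
\begin{proof}
Let $h'=(1-\Delta)^{-1}\omega_P$, $j'=-\nabla^\perp h'$ and $v'=j'+\sigma Y$. Then $\curl v'=2\pi\nu-h'$. Away from the atoms take the configuration $(\sqrt{1-\sigma},-v')$. Near an atom, the gauge transformation given by the translated phase of $\phi$ turns it into the smooth pair $(\phi,A+j-j')$. We get a configuration with field $h'$, and hence with degree $\deg P$. Both assertions now follow from
\[
(1-\sigma)|v'|^2=|j'|^2+\sigma(1-\sigma)|Y|^2-\sigma|j'-(1-\sigma)Y|^2,
\]
because $\int|j'|^2+h'^2=\langle\omega_P,\omega_P\rangle$ and $j=(1-s)v$.
\end{proof}

Let $0\le\zeta\le1$ be smooth and equal to $0$ or $1$ near each zero, with $s\le\frac12$ on $\{0<\zeta<1\}$. Put $P_\zeta=(\zeta s,v,\sum\zeta(p)n_p\delta_p)$ and $\omega_\zeta=\omega_{P_\zeta}$.

\begin{lemma}\label{exch}
If $P'$ is a piece, possibly empty, supported in the interior of $\{\zeta=1\}$, then
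\[
\F(P_\zeta)+\langle\omega_\zeta,\omega-\omega_\zeta\rangle-\mu\deg P_\zeta
\le\F(P')+\langle\omega_{P'},\omega-\omega_\zeta\rangle-\mu\deg P'+\err(\zeta),
\]
where $\err(\zeta)=C\int_{\{0<\zeta<1\}}|\nabla s|^2+s^2|\nabla\zeta|^2+s^2|v|^2$.
\end{lemma}
\begin{proof}
For $\sigma_1+\sigma_2=s$ with $\sigma_i\ge0$ we have $\sum\sigma_i^2\le s^2$ and $\sum\sigma_i(1-\sigma_i)\le s(1-s)+s^2$. Therefore
\[
E(u)\ge\F(P_\zeta)+\F(P_{1-\zeta})+\langle\omega_\zeta,\omega-\omega_\zeta\rangle-\err(\zeta).
\]
The disjoint union of $P'$ and $P_{1-\zeta}$ is a piece, on which $\F$ equals $\F(P')+\F(P_{1-\zeta})+\langle\omega_{P'},\omega-\omega_\zeta\rangle$. Compare $u$ with the configuration which Lemma \ref{piece} associates to it.
\end{proof}

\section{The separation of vortices}
For $p\in Z$ put $\psi_p(x)=n_ph(x)+\ln|x-p|$, and let $\bar\psi_p(r)$ be its mean on $\partial B_r(p)$.

\begin{lemma}\label{move}
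For small $\e$ the following hold.
\begin{itemize}
\item[(i)] $h(p)\le L+C$ if $n_p=1$, and $h(p)\ge-L/2-C$ if $n_p=-1$. Moreover $|h|\le CL$ on $\Omega$.
\item[(ii)] Fix $R\ge R_0$. If $|y-p|\ge R\e$, $|y-p|\to0$ and $\dist(y,Z\setminus\{p\})/\e\to\infty$, then
\[
\psi_p(y)\ge\bar\psi_p(2R\e)-CR^{-2}-o(1).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Let $\zeta_0$ be radial and non-increasing, equal to $1$ on $B_1$ and to $0$ outside $B_2$. Let $P_p,\omega_p$ correspond to $\zeta_p=\zeta_0((x-p)/R\e)$, and put $h_p=h-(1-\Delta)^{-1}\omega_p$.

We have $\int\omega_p=2\pi n_p$. By Lemma \ref{core}, $n_p\e^2\omega_p(p+\e x)$ converges uniformly to the nonnegative radial function $-r^{-1}[\zeta_0(r/R)(1-F^2)]'$. The rescaled gradient of $h_p$ converges to a field of modulus $(1-\zeta_0(r/R))(1-F^2)/r$. So the oscillation of $h_p$ on $B_{2R\e}(p)$ is at most $CR^{-2}+o(1)$, and
\begin{equation}\label{pair}
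\int\omega_ph_p=2\pi n_ph_p(p)+O(R^{-2})+o(1),\qquad\err(\zeta_p)\le CR^{-2}+o(1).
\end{equation}

(i) Take $R=R_0$. Then $\F(P_p)\ge\frac12\langle\omega_p,\omega_p\rangle\ge\pi L-C$ and $h_p(p)=h(p)-n_pL+O(1)$. Lemma \ref{exch} with $P'$ empty gives $2\pi n_ph(p)\le\pi L+n_p\mu+C$. This proves the bounds at the zeros. At a zero, $-\Delta h=2\det\nabla\phi$ has the sign of $n_p$. Together with \eqref{scalar}, this shows that
\begin{equation}\label{maxp}
\text{a positive local maximum of $h$ can occur only at a zero with }n_p=1.
\end{equation}
Likewise a negative local minimum can occur only at a zero with $n_p=-1$. Hence $|h|\le CL$.

(ii) If $|y-p|/\e$ stays bounded, use Lemma \ref{core}: up to constants, the rescaled $\psi_p$ converges to a radial function with derivative $(1-F^2)/r=O(r^{-3})$.

Suppose that $|y-p|/\e\to\infty$. Let $\zeta_y=\zeta_0((x-y)/3R\e)$. We apply Lemma \ref{exch} with $\zeta=\zeta_p+\zeta_y$, taking for $P'$ the translate of $P_p$ centred at $y$. The blow-up limit at $y$ is constant. So $\err(\zeta_y)=o(1)$, and $h_p$ has oscillation $o(1)$ on $\operatorname{supp}\zeta_y$. Also $\omega_{\zeta_y}$ has integral zero and is $o(\e^{-2})$, so $(1-\Delta)^{-1}\omega_{\zeta_y}=o(1)$ uniformly. Since $\F(P')=\F(P_p)$, we obtain from \eqref{pair}
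\[
n_ph_p(p)\le n_ph_p(y)+CR^{-2}+o(1).
\]
By (a), (c) and Newton's theorem, $n_ph_p-\psi_p$ equals the same constant, up to $o(1)$, at $y$ and on $\partial B_{2R\e}(p)$. This proves (ii).
\end{proof}

\begin{lemma}\label{sep}
For small $\e$ we have $\ell>1/L$, and $n_p=1$ for all $p\in Z$.
\end{lemma}
\begin{proof}
Let $r_*=\min(\ell,1/L)$.

Claim: for large fixed $R$ and $2R\e\le r\le r_*/4$,
\begin{equation}\label{neck}
|\bar\psi_p(r)-\bar\psi_p(2R\e)|\le C/R+o(1),\qquad\sup_{\partial B_r(p)}|\psi_p-\bar\psi_p(2R\e)|\le C .
\end{equation}
For $k\ge1$ with $r_k=2^kR\e\le r_*/4$, put $A_k=\{r_k\le|x-p|\le2r_k\}$ and $a_k=1+|\bar\psi_p(r_k)-\bar\psi_p(r_1)|$. By Lemma \ref{move}, the function $n_ph+\ln r_k-\bar\psi_p(r_1)+C$ is nonnegative on $\{0.6r_k\le|x-p|\le3r_k\}$, and $r_k^2|h|\le C/L$. Apply the Harnack and Caccioppoli inequalities to \eqref{scalar}. On a slightly larger annulus $A_k'\supset A_k$ they give
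\[
\sup_{A_k'}|\psi_p-\bar\psi_p(r_1)|+\|\nabla h\|_{L^2(A_k')}\le Ca_k .
\]
Then \eqref{west} gives $\|s\|_{L^2(A_k)}\le C\e a_k$. By Stokes' theorem,
\[
\bar\psi_p'(r)=\frac{n_p}{2\pi r}\Big(\int_{B_r(p)}h+\oint_{\partial B_r(p)}sv\cdot dx\Big).
\]
So the variation of $\bar\psi_p$ on $[r_k,2r_k]$ is at most $CLr_k^2+C2^{-k}R^{-1}a_k^2$. As $a_1=1$, induction gives $a_k\le2$ for large $R$ and small $\e$. The claim follows.

Suppose that $\ell\le1/L$ along a sequence $\e\to0$, and choose zeros with $|p-p'|=\ell$. Along a subsequence, $(Z-p)/\ell$ converges to a $1$-separated set $Z_\infty$. It contains $0$ and a unit vector $z$. Put
\[
b_\e(x)=n_ph(p+\ell x)+\ln\ell-\bar\psi_p(\ell/4).
\]
Use Lemma \ref{move}(ii) and \eqref{neck}, and let $R\to\infty$ after $\e\to0$. We get $b_\e+\ln|x|\ge-o(1)$ locally uniformly outside $Z_\infty$. This function has mean zero on $\partial B_{1/4}$. In the rescaled variables, $f\to1$ and $\dv(f^{-2}\nabla b_\e)\to0$ locally uniformly outside $Z_\infty$.

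By Harnack's inequality, a subsequence of $b_\e$ converges there, locally uniformly and weakly in $H^1_{loc}$, to a harmonic function $b$. The minimum principle gives $b=-\ln|x|$. But the flux of $f^{-2}\nabla b_\e$ through small circles around $z$ tends to $\pm2\pi$, and this passes to the limit after averaging over the radius. This contradiction shows that $\ell>1/L$.

Now fix $R$. By Lemma \ref{core}, $\bar\psi_p(2R\e)=n_ph(p)-L+O(1)$. On $\partial B_{1/4L}(p)$, \eqref{neck} and Lemma \ref{move}(i) therefore give
\[
h\le\ln L+C\quad\text{if }n_p=1,\qquad h\ge L/2-\ln L-C\quad\text{if }n_p=-1 .
\]
By \eqref{maxp}, the first bound holds everywhere outside the discs $B_{1/4L}(p)$ with $n_p=1$. So $n_p=-1$ is impossible.
\end{proof}

\begin{lemma}\label{decay}
Let $\varrho=\varrho(x)\ge\sqrt\e$ and $t=\min(\varrho,1)/8$. Then $|h(x)|\le CLe^{-0.9\varrho}$, and
\begin{gather}
\int_{B_t(x)}|\nabla s|^2+\lambda s^2+s^2|v|^2\le C\e^2L^4t^{-2}e^{-3.6\varrho},\label{d1}\\
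\int_{B_t(x)}s|v|\le C\e^2L^3t^{-1}e^{-2.7\varrho}.\label{d2}
\end{gather}
Moreover, for every $p\in Z$,
\begin{equation}\label{d3}
\int_{B_{\ell/2}(p)}e^{|x-p|}s|v|\le\e^{1/3}.
\end{equation}
\end{lemma}
\begin{proof}
The bound on $h$ is known if $\varrho\le3$. Otherwise test \eqref{scalar} with $\chi^2h$, where $\chi(y)$ is $e^{-0.95|y-x|}$ cut off between the radii $\varrho-2$ and $\varrho-1$. This gives $\int\chi^2h^2\le\int f^{-2}h^2|\nabla\chi|^2$. As $0.95^2<0.99$, we get $\int_{B_1(x)}h^2\le CL^2\varrho e^{-1.9\varrho}$. The local maximum estimate gives the bound on $h(x)$.

Interior estimates now give, whenever $\varrho\ge2R_0\e$,
\begin{equation}\label{d4}
\|v\|_{L^2(B_t(x))}+t^{1/2}\|v\|_{L^4(B_t(x))}\le CLe^{-0.9\varrho}.
\end{equation}
In \eqref{west} use $w|v|^2\le\lambda w^2/4+\e^2|v|^4$. Take for $\chi$ the function $\exp(-\dist(\cdot,B_t(x))/10\e)$, cut off between the radii $\varrho/4$ and $\varrho/2$. The derivative of the exponential is absorbed on the left. The cut-off contributes at most $Ce^{-\varrho/40\e}\le\e^2e^{-3.6\varrho}$. The weight makes the bounds \eqref{d4} summable over a covering of $B_{\varrho/2}(x)$. This proves \eqref{d1} for its first two terms. The third term and \eqref{d2} follow by the Cauchy-Schwarz inequality.

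Finally, $|v|\le C/|x-p|$ on $B_{2R_0\e}(p)$. With \eqref{d4} on dyadic annuli, this gives $\int_{B_{2\sqrt\e}(p)}|v|\le CL\sqrt\e$. The rest of the integral in \eqref{d3} is bounded by \eqref{d2}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm2}.}
For $q\in Z$, let $\zeta_q$ now be a cut-off equal to $1$ on $B_{0.35\ell}(q)$ and supported in $B_{0.4\ell}(q)$. Let $P_q,\omega_q$ correspond to it. On $\R^2$ we have
\[
\omega=\sum_{q\in Z}\omega_q-\curl Y_0,\qquad Y_0=\Big(1-\sum_q\zeta_q\Big)sv .
\]
By \eqref{d1} and $\ell>1/L$, $\err(\zeta_q)\le\e e^{-1.05\ell}$.

Let $p\ne q$, $x\in\operatorname{supp}\zeta_p$ and $y\in\operatorname{supp}\zeta_q$. For $k\le2$,
\[
|\nabla^kK(x-y)|\le CL^2K_0(|p-q|)e^{|x-p|+|y-q|}.
\]
Hence \eqref{d3} gives
\begin{equation}\label{pos}
\langle\omega_p,\omega_q\rangle_{\R^2}=2\pi K_0(|p-q|)\big(1+O(L^2\e^{1/3})\big)\ge\pi K_0(|p-q|).
\end{equation}

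Next we estimate $\int|\nabla K*\omega_p||Y_0|$. Write $\omega_p=\omega'-\curl Y''$, where $Y''$ is the restriction of $\zeta_psv$ to $|x-p|>0.3\ell$. By \eqref{d3}, $|\nabla K*\omega'|\le CL^2e^{-|x-p|}$ for $|x-p|\ge0.35\ell$. The same bound holds for $\nabla K*\curl Y''$ when $|x-p|\ge\ell/2$. By \eqref{d2}, these two parts contribute at most $\e e^{-1.05\ell}$. The operator $\nabla K*\curl$ is bounded on $L^2$. So, by \eqref{d1}, the remaining part is at most
\[
C\int_{\{0.3\ell<|x-p|<0.5\ell\}}s^2|v|^2\le\e e^{-1.05\ell}.
\]

Apply Lemma \ref{exch} to $\zeta_p$ with $P'$ empty, and unfold the pairings to $\R^2$. The $\Gamma$-translates of $p$ appear with weight $\frac12$, and the other zeros with weight $1$. By \eqref{pos},
\begin{equation}\label{self}
\F_{\R^2}(P_p)+\frac\pi2\sum_{q\in Z\setminus\{p\}}K_0(|p-q|)\le\mu+C\e e^{-1.05\ell}.
\end{equation}
Lemma \ref{piece} gives $\F_{\R^2}(P_p)\ge e_1$. Take $p$ in a closest pair. Since $e^{-1.05\ell}\le CK_0(\ell)$, we get $K_0(\ell)\le\mu-e_1$ for small $\e$.\qed

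\smallskip
From now on $\lambda\ge\lambda_0$ is fixed, where $\lambda_0>4$ is so large that Theorems A and \ref{thm2} hold. Constants may depend on $\lambda$.

\begin{lemma}\label{conv}
Consider minimizers as in Theorem \ref{thm2} with $\mu\to e_1$. In suitable gauges, their translates centred at zeros converge to $u_1$ in $C^\infty_{loc}$. Their translates centred at points with $\varrho\to\infty$ converge to the vacuum.
\end{lemma}
\begin{proof}
The local bounds of Lemma \ref{core} give compactness, and $\ell\to\infty$ by Theorem \ref{thm2}. The second assertion follows from Lemma \ref{decay}. A limit $u_\infty$ centred at zeros has exactly one zero, at the origin. By Lemma \ref{decay} and \eqref{d4}, it has finite energy and degree one. The identity in Lemma \ref{piece} holds for $u_\infty$. So lower semicontinuity and \eqref{self} give $E(u_\infty)\le\liminf\F_{\R^2}(P_p)\le e_1$. Now apply Theorem A.
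\end{proof}

\section{Construction of lattice solutions}
In the rest of the paper $d$ is large, $o(1)$ refers to $d\to\infty$, and constants are independent of $d$, $\Omega$ and the number of vortices.

The profile $f_1$ increases from $0$ to $1$, and $m$ decreases from $1$ to $0$; see \cite{GS}. Write $s_1,j_1,h_1$ for the fields of $u_1$. As $\lambda>4$, the decay estimates of \cite[Chapter III]{JT} and the equations give
\begin{equation}\label{tails}
m,\ j_1,\ h_1=O(e^{-0.99r}),\qquad s_1=O(e^{-1.98r}),
\end{equation}
together with all derivatives. The function $\omega_1=(1-\Delta)h_1=-(s_1m)'/r$ is positive and $O(e^{-2.9r})$. Put
\[
\beta=\frac1{2\pi}\int_{\R^2}\omega_1I_0(|x|)>0,\qquad V(r)=2\pi\beta^2K_0(r).
\]
By (b), $h_1=\beta K_0+O(e^{-2.8r})$ for $r\ge1$. Using (b) once more,
\begin{equation}\label{inter}
\int j_1\cdot j_1(\cdot-z)+h_1h_1(\cdot-z)=\int\omega_1h_1(\cdot-z)=V(|z|)+O(e^{-2|z|}).
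\end{equation}
This expansion can be differentiated in $z$, since (b) also applies to the derivatives of $K$.

Let $X\subset\R^2$ be nonempty, $\Gamma$-periodic and $0.99d$-separated. Let $(r_q,\theta_q)$ be polar coordinates at $q\in X$. We describe configurations by $\Gamma$-periodic pairs $(\phi,A)$ on $\R^2\setminus X$ such that $(e^{i\theta_q}\phi,A+\nabla\theta_q)$ extends across each $q$. Near $q$, all derivatives and norms are taken in this regular gauge. Rigid motions act on such pairs by change of variables. Unless stated otherwise, sums in global estimates run over $X/\Gamma$.

Cut off $1-f_1$ and $m$ between $r=2d$ and $r=3d$, and call the new profiles $\hat f,\hat m$. As in \cite{GS2}, put
\[
u_X=\Big(\prod_{q\in X}\hat f(r_q),\ -\sum_{q\in X}\hat m(r_q)\nabla\theta_q\Big).
\]
Each term of $E'(u_X)$ contains a truncation error or tails of two different vortices. By \eqref{tails},
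\begin{equation}\label{res}
E'(u_X)=O(e^{-0.98d}),
\end{equation}
together with its derivatives in $x$ and in the points of $X$.

Fix a nonzero, radial, non-increasing $\kappa\in C_c^\infty(B_1)$, and put $\kappa_q=\kappa(\cdot-q)$.

\begin{lemma}\label{coer}
Let $\tilde u=(\tilde\phi,\tilde A)$ satisfy $\|\tilde u-u_X\|_{C^3}=o(1)$.
\begin{itemize}
\item[(I)] With $M_q(\eta)=\int\operatorname{Re}(\bar{\tilde\phi}\xi)\nabla\kappa_q$, we have
\[
Q_{\tilde u}(\eta)\ge c\|\eta\|^2_{H^1(\Omega)}-C\sum_q|M_q(\eta)|^2 .
\]
\item[(II)] $-\Delta+|\tilde\phi|^2\ge c$, and its inverse is uniformly bounded from $C^{1,1/2}$ to $C^{3,1/2}$.
\end{itemize}
\end{lemma}
\begin{proof}
For a single vortex, $M_0$ acts on the two translation modes by the matrix $\frac12\int\nabla f_1^2\otimes\nabla\kappa$. This is a nonzero multiple of the identity. Thus Theorem B and G\aa rding's inequality give (I) for $u_1$. At the vacuum,
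\[
Q(\eta)=\int|\nabla\eta|^2+\lambda(\operatorname{Re}\xi)^2+(\operatorname{Im}\xi)^2+|a|^2 .
\]
In general, take a partition $\chi_\infty^2+\sum\chi_q^2=1$ with gradients $O(1/d)$, where $\chi_q=1$ on $B_{d/4}(q)$ and $\chi_q=0$ outside $B_{d/3}(q)$. Then
\[
Q_{\tilde u}(\eta)=Q_{\tilde u}(\chi_\infty\eta)+\sum_qQ_{\tilde u}(\chi_q\eta)+o(1)\|\eta\|_{H^1}^2 .
\]
On each support, the coefficients differ by $o(1)$ from those of the vacuum or of one vortex. This proves (I).

For (II), take $g\in C_c^\infty(B_2)$ with $-\Delta g\ge1$ on $B_1$. For small fixed $t>0$, the operator maps the positive function $1+t\sum_{q\in X}g(\cdot-q)$ to a function bounded below by a positive constant. Now use the maximum principle and Schauder estimates.
\end{proof}

\begin{lemma}\label{latt}
There is a solution $u_d=u_{\Lambda_d}+\eta_d$ of \eqref{GL} on $\R^2/\Lambda_d$, invariant under the rotation by $\pi/3$, with $\|\eta_d\|_{C^k}\le C_ke^{-0.9d}$ for every $k$.
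\end{lemma}
\begin{proof}
Let $\G=\G_{u_{\Lambda_d}}$. We solve $E'(u_{\Lambda_d}+\eta)+\G^*\G\eta=0$ among rotation invariant $\eta$. For such $\eta$ we have $M_0(\eta)=0$. So Lemma \ref{coer} gives a uniformly bounded inverse $L^2\to H^2$ for the linearization. The nonlinear terms are quadratic and cubic, and they are uniformly bounded multilinear maps from $H^2$ to $L^2$. By \eqref{res}, the contraction principle gives a solution with $\|\eta_d\|_{H^2}\le Cde^{-0.98d}$. Elliptic estimates give the $C^k$ bounds.

Put $\gamma=\G\eta_d$, and let $\phi_d,\phi_\Lambda$ be the scalar fields of $u_d,u_{\Lambda_d}$. By gauge invariance, $E'(u_d)$ is orthogonal to $(i\gamma\phi_d,\nabla\gamma)$. Hence $\int|\nabla\gamma|^2+\operatorname{Re}(\bar\phi_\Lambda\phi_d)\gamma^2=0$. Lemma \ref{coer}(II) gives $\gamma=0$, so $E'(u_d)=0$.
\end{proof}

We now attach the correction $\eta_d$ to a general set $X$. Let $c_0\le10^{-2}$ be a small absolute constant, chosen in Lemma \ref{cell}. Call $q\in X$ \emph{hexagonal} if its Voronoi cell $C_q$ has six sides and the six corresponding neighbours $q_k$ lie within $c_0d$ of the respective vertices of a regular hexagon with centre $q$ and side $d$. In this case put
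\[
t_{q,k}=|q_k-q|-d,\qquad\tau_q=\min(1,\max_k|t_{q,k}|).
\]
For all other $q$ put $\tau_q=1$.

Choose $\chi\in C_c^\infty(B_{0.6d})$, with bounded derivatives and invariant under the rotation by $\pi/3$, such that $\sum_{z\in\Lambda_d}\chi(\cdot-z)=1$. For hexagonal $q$, let $\eta_q$ be $\chi\eta_d$ rotated by the angle $\frac16\arg\sum_k(q_k-q)^6$ and translated to $q$. This is well defined by symmetry. Put
\[
\tilde u_X=(\tilde\phi_X,\tilde A_X)=u_X+\sum_{q\in X\text{ hexagonal}}\eta_q .
\]
Then $\tilde u_{\Lambda_d}=u_d$.

\begin{lemma}\label{expand}
There are numbers $W_*,c_*=O(e^{-3d/2})$, independent of $X$, such that $e(d)=e_1+3V(d)+W_*$ and
\begin{gather}
E(\tilde u_X)\ge\sum_q(e_1+W_*)+\frac12\sum_{q\ \mathrm{hex.}}\sum_{k=1}^6\big(V(d+t_{q,k})+c_*t_{q,k}\big)-e^{-1.4d}\sum_q\tau_q^2,\label{e1}\\
\|E'(\tilde u_X)\|_{L^2}^2+\sum_q\Big|\int|\tilde\phi_X|^2\nabla\kappa_q\Big|^2\le e^{-1.4d}\sum_q\tau_q^2 .\label{e2}
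\end{gather}
\end{lemma}
\begin{proof}
\emph{Step 1. Site energies.} Let $s_q,j_q,h_q,D\phi_q$ be the fields of the truncated vortex at $q$. Expand the products $\prod(1-s_q)$ in the energy density of $u_X$. We get the densities of the single vortices, the pair terms $j_q\cdot j_{q'}+h_qh_{q'}$, and a remainder. Each term of the remainder contains one of the following:
\begin{itemize}
\item two factors of the types $s_q,\nabla s_q,|D\phi_q|^2$, with different centres;
\item a factor $s_{q''}\,j_q\cdot j_{q'}$, with three different centres.
\end{itemize}
By \eqref{tails} and the triangle inequality, these terms are $O(e^{-1.9d})$. Put $\eta=\tilde u_X-u_X$. Then $E(\tilde u_X)-E(u_X)$ is the integral of $E'(u_X)\cdot\eta$ and of terms at least quadratic in $\eta,\nabla\eta$. This integrand is $O(e^{-1.8d})$ by \eqref{res} and Lemma \ref{latt}.

Both remainders are supported in $\bigcup B_{3d}(q)$. Distribute them among the points with weights $g_q/\sum_{q'}g_{q'}$, where $g_q$ is a fixed radial cut-off equal to $1$ on $B_{3d}(q)$ and supported in $B_{4d}(q)$. With \eqref{inter} we obtain
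\begin{equation}\label{sites}
E(\tilde u_X)=\sum_q\Big(e_1+W_q+\frac12\sum_{q'\in X,\ 0<|q'-q|\le1.6d}V(|q'-q|)\Big).
\end{equation}
Here $W_q$ also contains the truncation errors, the errors in \eqref{inter} and the pair terms of length between $1.6d$ and $6d$, each pair being shared equally by its ends.

Thus $|W_q|\le e^{-1.5d}$. Moreover $W_q$ depends only on $X\cap B_{10d}(q)$, and it is invariant under orientation preserving rigid motions. If the points near $q$ are a bounded displacement of a copy of $\Lambda_d$, they are all hexagonal and no distance is near $1.6d$. There $W_q$ is a smooth function of the points, and the same estimates bound its first two derivatives by $e^{-1.5d}$. Let $W_*$ be its value on $\Lambda_d$. Then \eqref{sites} gives the formula for $e(d)$.

\emph{Step 2. Local rigidity.} Put $\bar\tau_q=\max\{\tau_{q'}:|q'-q|\le100d\}$, so that $\sum\bar\tau_q^2\le C\sum\tau_q^2$. Call $q$ \emph{interior} if $\bar\tau_q<1$.

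By the separation, the only other points within $1.2d$ of a hexagonal point are its six neighbours. Hence, near an interior point, consecutive neighbours of a point are neighbours of each other. The bonds therefore form triangles with sides $d+O(\bar\tau_q)$, six around each vertex.

Let $\mathcal H\subset\Lambda_d$ consist of the points at graph distance at most $30$ from $0$. Adding one triangle at a time, we label the points near $q$ by $z\in\mathcal H$. After a rigid motion, their positions are $z+y_z$ with $|y_z|\le C\bar\tau_q$. Indeed, the third vertex of an almost equilateral triangle is a Lipschitz function of the other two vertices and of the side lengths, uniformly in the scale. By the separation, $B_{20d}(q)$ contains no unlabelled point.

\emph{Step 3. Proof of \eqref{e2}.} Consider $\int|\tilde\phi_X|^2\nabla\kappa_q$, and $E'(\tilde u_X)(x)$ for $x\in B_{3d}(q)$. Both are $O(e^{-0.9d})$. For interior $q$, so are their derivatives in $y$. Both vanish at $y=0$, because $u_d$ is a symmetric solution. So they are $O(e^{-0.9d}\bar\tau_q)$ for every $q$. This gives \eqref{e2}.

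\emph{Step 4. Proof of \eqref{e1}.} The differential of $W_q$ at $y=0$ vanishes on infinitesimal rigid motions. These are the only displacements of $\mathcal H$ which preserve all bond lengths to first order. So the differential is a linear combination of the linearized bond lengths, with coefficients $c_b=O(e^{-1.5d})$. By averaging, we may take $c_b$ invariant under the rotation by $\pi/3$. If $d+t_b$ is the length of the bond labelled $b$, Taylor's formula gives, for interior $q$,
\[
W_q=W_*+\sum_{b\subset\mathcal H}c_bt_b+O(e^{-1.5d}\bar\tau_q^2).
\]
Sum this over the interior points. Consider a bond of $X$ such that all points within $40d$ of it are interior. Its labels run exactly once through the bonds of $\mathcal H$ in one direction. So its total coefficient is $c_*=\frac13\sum_bc_b$.

Every other bond, and every non-interior point, is within $Cd$ of a point with $\tau=1$. Each of them changes the sum by $O(de^{-1.5d})$, and their number is at most $C\sum\tau_q^2$. Finally we drop the positive pair terms at non-hexagonal points in \eqref{sites}. This proves \eqref{e1}.
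\end{proof}

\section{The minimality and uniqueness of lattice solutions}
Define the pressure and the chemical potential of the lattice by
\[
\Pi(d)=-\frac{\sqrt3}{d}\big(V'(d)+c_*\big),\qquad\mu(d)=e(d)+\Pi(d)S_d .
\]
By (a) and Lemma \ref{expand},
\begin{equation}\label{asym}
\Pi(d)\sim\sqrt3\,V(d)/d,\qquad\mu(d)-e_1\sim\tfrac32\,d\,V(d).
\end{equation}

\begin{lemma}\label{cell}
If $X$ is $(d-\sqrt d)$-separated and $d$ is large, then
\[
E(\tilde u_X)\ge\mu(d)\,\#(X/\Gamma)-\Pi(d)|\Omega|+cV(d)\sum_q\tau_q^2 .
\]
\end{lemma}
\begin{proof}
Let $k_q$ be the number of sides of $C_q$. Euler's formula on the torus gives $\sum(k_q-6)\le0$. Hence
\begin{equation}\label{euler}
|\Omega|\ge\sum_q\mathcal A_q,\qquad\mathcal A_q:=|C_q|+\frac{d^2}{32}(k_q-6).
\end{equation}
There are two cases.
\begin{itemize}
\item[(I)] $q$ is not hexagonal. A convex $k$-gon containing the unit disc has area at least $k\tan(\pi/k)$, with equality only for the regular circumscribed polygon. For $k\ne6$,
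\[
k\tan(\pi/k)+(k-6)/8\ge2\sqrt3+0.03 .
\]
One checks $k\le8$ directly and uses $k\tan(\pi/k)>\pi$ for $k\ge9$. The polygon $\frac2d(C_q-q)$ contains $B_{1-o(1)}$. If it is a hexagon of area $2\sqrt3+o(1)$, then by compactness its sides approach those of a regular hexagon circumscribed about $B_1$, and $q$ is hexagonal. Thus $\mathcal A_q\ge S_d+cd^2$, with $c>0$ depending on $c_0$. By \eqref{asym}, for large $d$,
\[
\Pi\mathcal A_q\ge\Pi S_d+4V(d).
\]
\item[(II)] $q$ is hexagonal. Write $t_k=t_{q,k}$ and $r_k=(d+t_k)/2$. Let $\alpha_k$ be the angle between $q_k-q$ and $q_{k+1}-q$. Then
\[
\mathcal A_q=\sum_kr_kr_{k+1}\tan\frac{\alpha_k}2-\frac12(r_k-r_{k+1})^2\cot\alpha_k .
\]
Use $\tan\frac\alpha2\ge\frac1{\sqrt3}+\frac23(\alpha-\frac\pi3)+c(\alpha-\frac\pi3)^2$ and $\sum(\alpha_k-\frac\pi3)=0$. Young's inequality absorbs the mixed terms and gives
\[
\mathcal A_q\ge S_d+\frac d{2\sqrt3}\sum_kt_k-C\sum_kt_k^2 .
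\]
By (a), $V(d+t)-V(d)-V'(d)t\ge cV(d)\min(t^2,|t|)$ for $|t|\le c_0d$. In this range we also have $\Pi t^2\le2c_0V(d)\min(t^2,|t|)$. The constants $c,C$ here are absolute, so we can choose $c_0$ small enough to absorb the term $C\Pi\sum t_k^2$. The linear terms cancel by the definition of $\Pi$, and we get
\[
\frac12\sum_k\big(V(d+t_k)+c_*t_k\big)+\Pi\mathcal A_q\ge3V(d)+\Pi S_d+cV(d)\tau_q^2 .
\]
\end{itemize}
Sum over $q$ and use \eqref{e1} and \eqref{euler}. The lemma follows, since $e^{-1.4d}=o(V(d))$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm1}.}
Lemmas \ref{latt} and \ref{expand} give $u_d$ and the expansion of $e(d)$. We show that, for large $d$, every configuration of any degree on any flat torus satisfies
\begin{equation}\label{main}
E(u)\ge\mu(d)\deg u-\Pi(d)|\Omega|,
\end{equation}
with equality only for copies of $u_d$. The theorem follows, because the right side is $Ne(d)$ when $\deg u=N$ and $|\Omega|=NS_d$.

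After passing to a finite cover, we may assume that $\Gamma$ is as in Theorem \ref{thm2}. It suffices to consider a minimizer $u$ of $E-\mu(d)\deg$. If $\phi$ has no zero, then $\deg u=0$ and \eqref{main} is strict. Otherwise, Theorem \ref{thm2} and \eqref{asym} show that all zeros have degree one and that $\ell\ge d-C\ln d$.

The function $y\mapsto\int f_1^2\kappa(\cdot-y)$ has a non-degenerate critical point at $0$. By Lemma \ref{conv}, within $o(1)$ of each zero there is therefore a unique point $q$ with
\begin{equation}\label{centre}
\int|\phi|^2\nabla\kappa_q=0 .
\end{equation}
These points form a $\Gamma$-periodic, $(d-\sqrt d)$-separated set $X$, with $\#(X/\Gamma)=\deg u$.

Next we fix the gauge. Outside $\bigcup B_2(q)$ take $\phi>0$. On $B_1(q)$ take the gauge of Lemma \ref{conv} as the regular gauge. On the annuli in between, the two choices differ by $e^{i\theta_q}$ times a small phase, so we can interpolate. This gives $u=\tilde u_X+(\xi,a)$ with $\|(\xi,a)\|_{C^3}=o(1)$. By Lemma \ref{coer}(II) and the contraction principle, the equation
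\[
-\Delta\gamma+\operatorname{Im}(\overline{\tilde\phi_X}e^{i\gamma}\phi)=\dv a
\]
has a solution with $\|\gamma\|_{C^3}=o(1)$. After the gauge transformation $e^{i\gamma}$ we have
\[
u=\tilde u_X+\eta,\qquad\eta=(\xi,a),\qquad\|\eta\|_{C^2}=o(1),\qquad\G_{\tilde u_X}\eta=0 .
\]

The cubic and quartic terms of the energy are bounded by $C\|\eta\|_{L^\infty}\|\eta\|_{H^1}^2$. Hence
\[
E(u)\ge E(\tilde u_X)-\|E'(\tilde u_X)\|_{L^2}\|\eta\|_{L^2}+\tfrac12Q_{\tilde u_X}(\eta)-o(1)\|\eta\|_{H^1}^2 .
\]
By \eqref{centre}, $2M_q(\eta)=-\int(|\tilde\phi_X|^2+|\xi|^2)\nabla\kappa_q$. So \eqref{e2} gives
\[
\sum_q|M_q(\eta)|^2\le e^{-1.4d}\sum_q\tau_q^2+o(1)\|\eta\|_{L^2}^2 .
\]
Combining these two estimates with Lemma \ref{coer}(I), \eqref{e2} and Lemma \ref{cell}, we arrive at
\[
E(u)\ge\mu(d)\deg u-\Pi(d)|\Omega|+c\|\eta\|_{H^1}^2+cV(d)\sum_q\tau_q^2 .
\]
This proves \eqref{main}. A configuration which gives equality in \eqref{main} is itself a minimizer, so for it $\eta=0$ and all $\tau_q=0$. The bonds of $X$ then tile the plane by equilateral triangles of side $d$. Thus $X$ is a copy of $\Lambda_d$, and $u=\tilde u_X$ is a copy of $u_d$.\qed

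\smallskip
\noindent\textbf{Proof of Corollary \ref{cor}.}
Letting $d\to\infty$ in \eqref{main} gives $E(u)\ge e_1\deg u$. Together with $E\ge0$, this proves the first assertion.

For the second, put $\Phi(n)=\sup_{d\ge d_0}(\mu(d)n-\Pi(d))$. This is a finite convex function with $\Phi(0)=0$. By \eqref{main}, $E(u)/|\Omega|\ge\Phi(\deg u/|\Omega|)$, and $\Phi(1/S_d)=e(d)/S_d$ for $d\ge d_0$. We may assume that $H_0:=e(d_0)/2\pi>H_{c_1}$.

Let $H_{c_1}<H<H_0$. Since $e(d)\to e_1$, the function $\Phi(n)-2\pi Hn$ is negative for small $n>0$. It is positive at $n=1/S_{d_0}$. By convexity, its global minimum is attained at some $n=1/S_d$ with $d>d_0$. The solution $u_d$ realizes this value.\qed

\begin{thebibliography}{99}
\bibitem{Ab} A. A. Abrikosov, On the magnetic properties of superconductors of the second group, Soviet Phys. JETP 5 (1957), 1174--1182.
\bibitem{ABG} S. Alama, L. Bronsard and T. Giorgi, Uniqueness of symmetric vortex solutions in the Ginzburg-Landau model of superconductivity, J. Funct. Anal. 167 (1999), 399--424.
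\bibitem{FT} L. Fejes T\'oth, Lagerungen in der Ebene, auf der Kugel und im Raum, Springer, 1953.
\bibitem{GS} S. Gustafson and I. M. Sigal, The stability of magnetic vortices, Comm. Math. Phys. 212 (2000), 257--275.
\bibitem{GS2} S. Gustafson and I. M. Sigal, Effective dynamics of magnetic vortices, Adv. Math. 199 (2006), 448--498.
\bibitem{HL} G. Huang and C.-S. Lin, Uniqueness of topological solutions of self-dual Chern-Simons equation with collapsing vortices, arXiv:1412.8317.
\bibitem{JT} A. Jaffe and C. Taubes, Vortices and Monopoles, Birkh\"auser, 1980.
\bibitem{KRA} W. H. Kleiner, L. M. Roth and S. H. Autler, Bulk solution of Ginzburg-Landau equations for type II superconductors: upper critical field region, Phys. Rev. 133 (1964), A1226--A1227.
\bibitem{Mi} P. Mironescu, Les minimiseurs locaux pour l'\'equation de Ginzburg-Landau sont \`a sym\'etrie radiale, C. R. Acad. Sci. Paris 323 (1996), 593--598.
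\bibitem{PR} F. Pacard and T. Rivi\`ere, Linear and Nonlinear Aspects of Vortices, Birkh\"auser, 2000.
\bibitem{Ri} T. Rivi\`ere, Towards Jaffe and Taubes conjectures in the strongly repulsive limit, Manuscripta Math. 108 (2002), 217--273.
\bibitem{RS} S. Rota Nodari and S. Serfaty, Renormalized energy equidistribution and local charge balance in 2D Coulomb systems, Int. Math. Res. Not. (2015), 3035--3093.
\bibitem{Sa} E. Sandier, Locally minimising solutions of $-\Delta u=u(1-|u|^2)$ in $\R^2$, Proc. Roy. Soc. Edinburgh Sect. A 128 (1998), 349--358.
\bibitem{SS} E. Sandier and S. Serfaty, From the Ginzburg-Landau model to vortex lattice problems, Comm. Math. Phys. 313 (2012), 635--743.
\bibitem{Se} S. Serfaty, Ginzburg-Landau vortices, Coulomb gases, and Abrikosov lattices, C. R. Physique 15 (2014), 539--546.
\bibitem{Sh} I. Shafrir, Remarks on solutions of $-\Delta u=(1-|u|^2)u$ in $\R^2$, C. R. Acad. Sci. Paris 318 (1994), 327--331.
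\bibitem{ST} I. M. Sigal and T. Tzaneteas, Abrikosov vortex lattices at weak magnetic fields, J. Funct. Anal. 263 (2012), 675--702.
\bibitem{Th} F. Theil, A proof of crystallization in two dimensions, Comm. Math. Phys. 262 (2006), 209--236.
\bibitem{TS} T. Tzaneteas and I. M. Sigal, Abrikosov lattice solutions of the Ginzburg-Landau equations, Contemp. Math. 535 (2011), 195--213.
\end{thebibliography}
\end{document}
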